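\documentclass[12pt]{amsart}
\usepackage[a4paper,hmargin=2.7cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sech}{sech}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\Zt}{\hat Z^{(2)}_N}

\begin{document}

\title[Free energy fluctuations up to and at criticality]{Fluctuations of the free energy of the mixed $p$-spin model up to and at the critical temperature}
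\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the limit law of the partition function, divided by its mean, of the mixed $p$-spin Ising model without external field, for every mixture and every temperature. The Gaussian limit for the free energy obtained by Banerjee and Belius at high enough temperature holds exactly when $\beta<\beta_c$. If the phase transition is discontinuous, then at $\beta_c$, and in a window of width $N^{-1/2}$ around it, this Gaussian is shifted by the logarithm of an explicit Gaussian orthant probability. In the pure $p$-spin model with $p\ge3$ the critical partition function is asymptotically one half of its mean.
\end{abstract}

\maketitle

\section{Introduction}

The mixed $p$-spin models extend the Sherrington-Kirkpatrick (SK) model by interactions of higher order. Below a critical inverse temperature $\beta_c$ their free energy agrees to leading order with the annealed one \cite{Tal11}. Banerjee and Belius \cite{BB21} showed that the correction is asymptotically Gaussian, and is given by cycle counts of the $2$-spin interaction, in the range where the plain second moment method works. They asked whether this persists up to $\beta_c$, or whether a second high temperature regime appears. This article shows that it persists. It also determines what happens at $\beta_c$ when the transition is discontinuous: there the partition function loses a deterministic fraction of its mass.

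To state the results, let $\xi(x)=\sum_{p\ge2}\alpha_px^p$ be non-zero, with $\alpha_p\ge0$ and radius of convergence larger than one. Let $H_N$ be a centered Gaussian process on $\{\pm1\}^N$ with
\begin{equation}\label{eq:cov}
\E[H_N(\sigma)H_N(\tau)]=N\xi(R(\sigma,\tau)),\qquad R(\sigma,\tau)=\sigma\cdot\tau/N.
\end{equation}
With $E$ denoting the uniform average over $\{\pm1\}^N$, put
\[
Z_N=E[e^{\beta H_N(\sigma)}],\qquad F_N=\log Z_N,\qquad \hat Z_N=Z_N/\E[Z_N]=Z_Ne^{-N\beta^2\xi(1)/2}.
\]
Let $B$ be a standard Brownian motion, $\ell(r)=\log\cosh(r+B(r))$ and $\psi(r)=\E[\ell(r)]-r/2$. For a power series $\zeta$ with non-negative coefficients define
\[
\theta_\zeta(q)=q\zeta'(q)-\zeta(q),\qquad \phi_\zeta(q)=\psi(\zeta'(q))-\tfrac12\theta_\zeta(q),
\]
and write $\phi_\beta$ for $\phi_{\beta^2\xi}$. Let
\[
\beta_c=\sup\{\beta>0:\phi_\beta\le0\text{ on }[0,1]\},\qquad T=\{q\in(0,1]:\phi_{\beta_c}(q)=0\}.
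\]
This $\beta_c$ is the static critical inverse temperature (see \cite{Tal11,Che19}; the proofs below also show it). One always has $2\alpha_2\beta_c^2\le1$, and we call the transition \emph{discontinuous} if the inequality is strict. This is the case, for instance, if $\alpha_2<\xi(1)/(4\log2)$.

For a discontinuous transition, $T=\{q_1<\dots<q_k\}$ is finite and non-empty. With $\zeta=\beta_c^2\xi$, let $(\cG_1,\dots,\cG_k)$ be a centered Gaussian vector with covariance
\[
\Sigma_{ij}=\Cov\big(\ell(\zeta'(q_i)),\ell(\zeta'(q_j))\big)-\theta_\zeta(q_i\wedge q_j),
\]
and set
\begin{equation}\label{eq:vartheta}
\vartheta(u)=\P\big(\cG_j+u\beta_c\xi(q_j)\le0\text{ for all }j\big),\qquad u\in\mathbb R.
\end{equation}
We will show that $\Sigma$ is positive semi-definite, that $\Sigma_{jj}>0$ and that $0<\vartheta(u)<1$. In particular $\vartheta(0)=1/2$ if $k=1$.

We let the inverse temperature $\beta_N\to\beta$ depend on $N$, and consider two regimes.
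\begin{itemize}
\item[(H)] $\beta_N=\beta\in(0,\beta_c)$. Here we set $\vartheta=1$.
\item[(C)] The transition is discontinuous, $\beta=\beta_c$ and $\beta_N=\beta_c+u/\sqrt N$ for a fixed $u\in\mathbb R$. Here we set $\vartheta=\vartheta(u)$.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $\xi$ be any mixture. In regimes (H) and (C), with $s^2=-\frac12\log(1-2\alpha_2\beta^2)$,
\begin{equation}\label{eq:main}
F_N-N\frac{\beta_N^2}{2}\xi(1)\overset{D}{\to}\mathcal N\Big(\log\vartheta-\frac12s^2,\ s^2\Big).
\end{equation}
For every other fixed $\beta>0$, that is if $\beta>\beta_c$ or $\beta=\beta_c=1/\sqrt{2\alpha_2}$, we have $F_N-N\beta^2\xi(1)/2\to-\infty$ in probability.
\end{theorem}

Thus the conclusion of \cite[Theorem 1.1]{BB21} holds if and only if $\beta<\beta_c$. Behind \eqref{eq:main} is an estimate in terms of the $2$-spin component. Write $H_N=\sqrt{\alpha_2}H_N^2+\tilde H_N$ with independent summands, where $H_N^2(\sigma)=(2N)^{-1/2}\sum_{i,j}J_{ij}\sigma_i\sigma_j$ and $J$ is a GOE matrix with off-diagonal variance one. Let $\Zt$ be the normalized partition function of $\sqrt{\alpha_2}H_N^2$ at inverse temperature $\beta$, let $\mu=\sqrt{2\alpha_2}\beta$, and let
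\[
C_{N,n}=N^{-n/2}\sum_{i_1,\dots,i_n\text{ distinct}}J_{i_1i_2}\cdots J_{i_ni_1}-(N-1)1_{n=2}.
\]

\begin{theorem}\label{thm:est}
In regimes (H) and (C) we have $\hat Z_N/\Zt\overset{P}{\to}\vartheta$, and
\[
F_N-N\frac{\beta_N^2}{2}\xi(1)-\sum_{n=1}^\infty\frac{2\mu^nC_{N,n}-\mu^{2n}}{4n}\overset{P}{\to}\log\vartheta.
\]
\end{theorem}

\begin{corollary}\label{cor:pure}
If $\xi(x)=x^p$ with $p\ge3$, then $k=1$, and at $\beta=\beta_c$ we have $Z_N/\E[Z_N]\overset{P}{\to}1/2$.
\end{corollary}

The limit \eqref{eq:main} degenerates when $s=0$ or $s=\infty$. The next result gives rescaled limits in these cases.

\begin{theorem}\label{thm:resc}
(a) Let $\alpha_2=0$, $0<\beta<\beta_c$ and $v_N=E^{\otimes2}\big[N\beta^2\xi(R)+\frac12N^2\beta^4\xi(R)^2\big]$. Then
\[
\big(F_N-N\beta^2\xi(1)/2\big)/\sqrt{v_N}\overset{D}{\to}\mathcal N(0,1).
\]
(b) Let $\beta=\beta_c=1/\sqrt{2\alpha_2}$, $\alpha_3=0$ and $T=\emptyset$. Then $\hat Z_N/\Zt\overset{P}{\to}1$ and
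\[
\Big(F_N-N\beta^2\xi(1)/2+\tfrac1{12}\log N\Big)\Big/\sqrt{\tfrac16\log N}\overset{D}{\to}\mathcal N(0,1).
\]
\end{theorem}

\subsection{Previous work}
For the SK model the Gaussian limit below $\beta_c$ is due to Aizenman, Lebowitz and Ruelle \cite{ALR87}. Du and Huang \cite{DH26} treated the critical SK model, and \cite{CLSX26} its critical window. For mixed models, \cite{BB21} and the cluster expansion of Dey and Wu \cite{DW22} stop at the second moment threshold. For pure $p$-spin models without diagonal terms, central limit theorems were proved in \cite{BKL02} and, up to Talagrand's lower bound on $\beta_c$, in \cite{BS22}. For pure models Chen \cite{Che19} bounded the size of the fluctuations for all $\beta<\beta_c$. The constant $1/2$ is known for the critical random energy model \cite{BKL02}. We are not aware of an earlier limit theorem at a discontinuous transition of a $p$-spin model.

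Using a planted model to pass the second moment threshold is an established idea; see \cite{CEJKK18} for diluted models and \cite{EKJ20} for spiked matrices. Our truncation is the ``free energy typicality'' of Huang and Sellke \cite{HS23}, who build on \cite{EMS23}. The function $\phi$ is the replica symmetric potential of the spiked tensor model \cite{LMLKZ17}. We also use Guerra's interpolation \cite{Gue03}, its application to characteristic functions by Guerra and Toninelli \cite{GT02}, and the cavity method \cite{Tal11}.

Apart from standard Gaussian tools we rely on two results, both about the pure $2$-spin model. By \cite[Theorems 1.1 and 1.2]{BB21}, if $\mu<1$ then
\begin{equation}\label{eq:BB}
\log\Zt\overset{D}{\to}\mathcal N(-\tfrac12s^2,s^2),\qquad
\log\Zt-\sum_{n\ge1}\frac{2\mu^nC_{N,n}-\mu^{2n}}{4n}\overset{P}{\to}0
\end{equation}
(this is trivial if $\alpha_2=0$). By \cite{DH26}, if $\mu=1$ then
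\begin{equation}\label{eq:DH}
\Big(\log\Zt+\tfrac1{12}\log N\Big)\Big/\sqrt{\tfrac16\log N}\overset{D}{\to}\mathcal N(0,1).
\end{equation}
The latter is needed only for Theorem \ref{thm:resc}(b).

\subsection{Outline of proof}
Weighting the disorder by $\hat Z_N$ produces a planted model, in which one random configuration is favored. We split its partition function according to the overlap with that configuration. Small overlaps contribute $O(1)$, and overlap $q$ contributes at most about $e^{N\phi(q)}$ (Section \ref{sec:planted}). In regime (H) only small overlaps matter, and a truncated second moment compares $\hat Z_N$ with $\Zt$.

In regime (C) the overlaps near $T$ contribute roughly $\exp\big(\sqrt N\max_j(\cG_j+u\beta_c\xi(q_j))\big)$. This is negligible with probability $\vartheta$, and enormous otherwise. Configurations of the second kind carry a fraction $1-\vartheta$ of $\E[Z_N]$, but they do not contribute in a typical sample. To prove this we must locate the planted free energy to precision $o(\sqrt N)$, and show that the two alternatives occur independently for two planted configurations. This is done in Section \ref{sec:window}. The second moment argument follows in Section \ref{sec:second}.

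\subsection{Discussion}
The total variation distance between the planted and the original law of the disorder is $\E[(1-\hat Z_N)_+]$. By Corollary \ref{cor:pure} it tends to $1/2$ at the detection threshold of the Rademacher spiked $p$-tensor. By \cite{Che19} it tends to $0$ below the threshold and to $1$ above it.

One case with $\beta\le\beta_c$ is not fully resolved. If $\beta=\beta_c=1/\sqrt{2\alpha_2}$ and either $\alpha_3>0$ or $T\neq\emptyset$, we prove that $\log\hat Z_N\to-\infty$, but we do not find a rescaled limit.

\section{Free energy of the planted model at fixed overlap}\label{sec:planted}

Throughout, $N$ is large, $c$ and $C$ are positive constants independent of $N$, and $o_P(1)$ denotes a term tending to zero in probability.

\subsection{The potential}
Let $\gamma(r)=\E\tanh(r+B(r))$. If $\epsilon$ is an independent uniform sign, then $\tanh(\epsilon r+B(r))$ is the conditional mean of $\epsilon$ given the path of $\epsilon r'+B(r')$ for $r'\le r$. Hence
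\begin{equation}\label{eq:mart}
\E[\tanh(r+B(r))\tanh(r'+B(r'))]=\gamma(r)\qquad\text{for }r\le r',
\end{equation}
and It\^o's formula gives $\psi'=\gamma/2$. Also $1-\gamma(r)=\E\sech^2(r+B(r))=e^{-r/2}\E\sech B(r)$, so the Fourier transform of $\sech$ gives
\begin{equation}\label{eq:laplace}
\gamma(r)=1-\int_0^\infty e^{-r(1+w^2)/2}\sech(\pi w/2)\,dw .
\end{equation}
Therefore $\psi$ is smooth on $[0,\infty)$ with $\psi''>0$, and analytic on $(0,\infty)$. Moreover $\psi(r)\le r^2/4$ and $\psi(r)\sim r^2/4$ as $r\to0$.

\begin{lemma}[Zeros of the potential]\label{lem:phi}
We have $0<\beta_c^2\le2\log2/\xi(1)$ and $2\alpha_2\beta_c^2\le1$. If $0<\beta<\beta_c$ then $\phi_\beta<0$ on $(0,1]$. If the transition is discontinuous, then $T$ is a finite non-empty subset of $(0,1)$, and each $q\in T$ is a zero of finite order with
\[
\gamma(\beta_c^2\xi'(q))=q,\qquad \partial_\beta\phi_\beta(q)|_{\beta=\beta_c}=\beta_c\xi(q).
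\]
\end{lemma}

\begin{proof}
As $q\to0$ we have $\xi'(q)^2/(2\theta_\xi(q))\to2\alpha_2$. So $\phi_\beta\le0$ for small $\beta$, and
\[
\phi_\beta(q)=\tfrac12\beta^2\theta_\xi(q)\big(2\alpha_2\beta^2-1+o(1)\big)\qquad\text{as }q\to0,
\]
locally uniformly in $\beta$. From $\psi(r)\ge r/2-\log2$ we get $\phi_\beta(1)\ge\beta^2\xi(1)/2-\log2$. By strict convexity of $\psi$, $\beta^{-2}\phi_\beta(q)$ is strictly increasing in $\beta$ for $q>0$. These facts give the claims in the first two sentences.

In the discontinuous case, $\phi_\beta<0$ on a fixed interval $(0,\eta]$ for all $\beta$ near $\beta_c$. So $T\ne\emptyset$, since otherwise $\beta_c$ could be increased. The rest follows from analyticity and from $\phi_\zeta'(q)=\frac12\zeta''(q)(\gamma(\zeta'(q))-q)$, which is negative at $q=1$.
\end{proof}

\subsection{The planted model}
Fix $M>1$ and $\eta\in(0,1)$. In this section $\zeta(x)=\kappa\xi(x)+hx$ with $\kappa\in[1/M,M]$ and $h\in[0,M]$, and constants depend only on $\xi,M,\eta$. We drop the subscript $\zeta$ when possible.

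Let $W$ be a centered Gaussian process with covariance $N\zeta(R)$, and let $\sigma^*$ be an independent uniform configuration. Put $m=m(\sigma)=R(\sigma,\sigma^*)$ and
\[
\cH(\sigma)=W(\sigma)+N\zeta(m)-\tfrac N2\zeta(1),\qquad L(A)=E[e^{\cH}1_{m\in A}],\qquad f(A)=\E\log L(A).
\]
Sets $A$ are always intersected with the set of possible overlaps, and $A$ is omitted if there is no restriction. We write $\la\cdot\ra_A$ for the average over independent samples $\sigma^1,\sigma^2$ of the Gibbs measure restricted to $\{m\in A\}$, and $R_{12}=R(\sigma^1,\sigma^2)$. The following facts are standard, and hold for all bounded $\kappa,h\ge0$.

\begin{itemize}
\item[(P1)] Weighting the law of $W$ by $e^{W(\tau)-N\zeta(1)/2}$ adds $N\zeta(R(\cdot,\tau))$ to $W$. So if $\zeta=\beta^2\xi$ then $\E[\hat Z_Ng(\hat Z_N)]=\E[g(L)]$. By Bayes' formula, the law of $\sigma^*$ given $\cH$ is the Gibbs measure. This gives the Nishimori identity $\E\la g(m)\ra=\E\la g(R_{12})\ra$.
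\item[(P2)] The law of $L(A)$ does not depend on $\sigma^*$. By Gaussian concentration, $\log L(A)-f(A)$ is sub-Gaussian with variance proxy $N\zeta(1)$. Hence $f(A_1\cup\dots\cup A_n)\le\max_if(A_i)+C\sqrt{N\log n}$.
\item[(P3)] We have $\E L(\{y\})\le e^{N(\zeta(y)-y^2/2)}$. Since $W(-\,\cdot)$ has the same law as $W$, we also have $f(\{-y\})=f(\{y\})-N(\zeta(y)-\zeta(-y))$.
\end{itemize}

We will use Gaussian integration by parts in the following form. Let $\cK^a_t$ be finitely many jointly Gaussian processes, whose means $M^a$ and covariances $C^{ab}$ are affine in $t$. Let $\Lambda^a$ be their log partition functions, each restricted to a fixed set. For smooth $\Phi$ whose derivatives grow at most exponentially,
\begin{equation}\label{eq:ibp}
\begin{split}
\frac d{dt}\E\Phi(\Lambda)={}&\sum_a\E\Big[\partial_a\Phi\,\big\la\dot M^a(\sigma^1)+\tfrac12\dot C^{aa}(\sigma^1,\sigma^1)-\tfrac12\dot C^{aa}(\sigma^1,\sigma^2)\big\ra_a\Big]\\
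&+\frac12\sum_{a,b}\E\Big[\partial_{ab}\Phi\,\la\dot C^{ab}(\sigma^1,\sigma^2)\ra_{a,b}\Big],
\end{split}
\end{equation}
where $\la\cdot\ra_{a,b}$ samples $\sigma^1$ from system $a$ and $\sigma^2$ independently from system $b$. We always apply this conditionally on the planted configurations.

For $q\in(0,1]$ and $t\in[0,1]$ let $\zeta_{q,t}(x)=t\zeta(x)+(1-t)\zeta'(q)x$. With $\mathbf B$ an independent $N$-dimensional Brownian motion, define
\[
\cH_{q,t}(\sigma)=\sqrt t\,W(\sigma)+\sqrt{1-t}\,\mathbf B(\zeta'(q))\cdot\sigma+N\zeta_{q,t}(m)-\tfrac N2\zeta_{q,t}(1)-\tfrac N2(1-t)\theta(q).
\]
Apart from the last constant, this is the planted model for $\zeta_{q,t}$. Let $\Lambda_{q,t}(A)=\log E[e^{\cH_{q,t}}1_{m\in A}]$ and $f_{q,t}(A)=\E\Lambda_{q,t}(A)$. Then $f_{q,1}(A)=f(A)$. At $t=0$ the spins decouple, and $f_{q,0}=N\phi(q)$. With
\[
D_q(y)=\zeta(y)-\zeta(q)-\zeta'(q)(y-q)=\zeta(y)-\zeta'(q)y+\theta(q),
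\]
formula \eqref{eq:ibp} and the Nishimori identity give
\begin{equation}\label{eq:deriv}
\partial_tf_{q,t}(A)=N\,\E\big\la D_q(m)-\tfrac12D_q(R_{12})\big\ra_{q,t,A},\qquad\partial_tf_{q,t}=\tfrac N2\E\la D_q(m)\ra_{q,t}.
\end{equation}

If $\xi$ has odd terms, $D_q$ can be negative. Let $\nn(y)=1_{y<-\eta}$ if $\xi$ is not even, and $\nn\equiv0$ if it is. Then
\begin{equation}\label{eq:D}
c(y-q)^2-C\nn(y)\le D_q(y)\le C(y-q)^2\qquad\text{for }q\in[\eta,1],\ y\in[-1,1].
\end{equation}
Indeed, $y^p-q^p-pq^{p-1}(y-q)$ is at least $(p-1)q^{p-2}(y-q)^2$ for $y\ge0$. For $y<0$ it is at least $(p-1)q^p$, provided that $p$ is even or $y\ge-q$.

\begin{lemma}[Negative overlaps]\label{lem:neg}
There are $\delta,c>0$ such that the following holds for all $q\in[\eta,1]$ and $t\in[0,1]$. Suppose that $f_{q,t}(A)\ge f_{q,t}-\delta N$. Let $V$ be a random function such that $|V|\le\delta N$ on $\{m\in A\}$ with probability at least $1-e^{-N}$. Then the Gibbs measure of $\cH_{q,t}+V$ on $\{m\in A\}$ satisfies $\E\la\nn(R_{12})\ra\le e^{-cN}$.
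\end{lemma}

\begin{proof}
We may assume that $\xi$ is not even. Then $\zeta_{q,t}(y)-\zeta_{q,t}(-y)\ge c$ for $y\ge\eta$, uniformly in $q$ and $t$. By (P1)--(P3) there is a $\delta>0$ with
\[
\E\la\nn(R_{12})\ra_{q,t}=\E\la\nn(m)\ra_{q,t}\le e^{-20\delta N}.
\]
Outside an event of exponentially small probability we thus have $\la\nn(R_{12})\ra_{q,t}\le e^{-10\delta N}$, $\Lambda_{q,t}(A)\ge\Lambda_{q,t}-2\delta N$ and $|V|\le\delta N$. Restricting to $A$ and adding $V$ then increases the average of $\nn(R_{12})$ by a factor of at most $e^{8\delta N}$.
\end{proof}

\begin{proposition}[Bounds on the planted free energy]\label{prop:bounds}
There is an $\varepsilon_0>0$ such that the following holds for all $q\in[\eta,1]$.
\begin{itemize}
\item[(a)] $f\ge N\phi(q)-1$.
\item[(b)] If $0\le\varepsilon\le\varepsilon_0$, $A\subset[q-\varepsilon,q+\varepsilon]\cap[\eta,1]$ and $f(A)\ge f-\delta N/2$, then
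\[
f(A)\le N\max_A\phi+C\sqrt{N\varepsilon\log N}+C\log N.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Part (a) follows from \eqref{eq:deriv}, \eqref{eq:D} and Lemma \ref{lem:neg}.

For (b) let $g(t)=f_{q,t}-f_{q,t}(A)$. The same three facts show that $g'(t)\ge-CN\varepsilon^2-1$ whenever $g(t)\le\delta N$. We have $g(1)\le\delta N/2$. Letting $t$ decrease from $1$, we conclude for small $\varepsilon_0$ that
\begin{equation}\label{eq:boot}
f_{q,t}(A)\ge f_{q,t}-\delta N\qquad\text{for all }t\in[0,1].
\end{equation}

We now interpolate on all overlaps in $A$ at once, letting the parameter $q$ follow the overlap. With $B'$ a further independent Brownian motion, define on $\{m\in A\}$
\[
\cK_t(\sigma)=\cH_{m(\sigma),t}(\sigma)+\sqrt{tN}\,B'(\theta(m(\sigma))).
\]
Since $\zeta'$ and $\theta$ are increasing on $[0,1]$, this process has
\[
\dot C(\sigma^1,\sigma^2)=ND_{m(\sigma^1)\wedge m(\sigma^2)}(R_{12}),\qquad \dot M(\sigma)=-\tfrac12\dot C(\sigma,\sigma).
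\]
Up to a term not depending on $\sigma$, the difference $V=\cK_t-\cH_{q,t}$ is Gaussian with mean and variance $O(N\varepsilon)$. By a union bound over $\sigma$, it satisfies the hypothesis of Lemma \ref{lem:neg} if $\varepsilon_0$ is small. So \eqref{eq:ibp}, \eqref{eq:D} and \eqref{eq:boot} give $\frac d{dt}\E\log E[e^{\cK_t}1_{m\in A}]\le1$.

At $t=1$ this expectation is at least $f(A)$, by Jensen's inequality in $B'$. Therefore
\[
f(A)\le1+\E\log\sum_{y\in A}e^{\Lambda_{y,0}}\le C\log N+\E\max_{y\in A}\Lambda_{y,0}.
\]
Here $\E\Lambda_{y,0}=N\phi(y)$. Since $\log\cosh$ is Lipschitz, $\Lambda_{y,0}-\Lambda_{q,0}$ is a sum of $N$ independent terms of sub-Gaussian norm $O(\sqrt\varepsilon)$. The maximal inequality for at most $N+1$ sub-Gaussian variables gives (b).
\end{proof}

Taking $\varepsilon=0$ and using (P3), we obtain for all possible overlaps $y\in[\eta,1]$
\begin{equation}\label{eq:slice}
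f(\{-y\})\le f(\{y\})\le\max\{N\phi(y)+C\log N,\ f-\delta N/2\}.
\end{equation}
From now on we write $L^\out=L(\{y:|y|>\eta\})$.

\begin{corollary}[Large overlaps are negligible]\label{cor:out}
Let $\zeta=\beta^2\xi$ and suppose that $\phi_\beta<0$ on $(0,1]$. Then for every $\eta$ there is a $c>0$ with $\P(L^\out>e^{-cN})\le e^{-cN}$.
\end{corollary}

\begin{proof}
By (P2) and (P3), some $y\ge0$ has $f(\{y\})\ge f-C\sqrt{N\log N}$. Fix any $\eta'>0$. If $y<\eta'$ then $f(\{y\})\le N\zeta(\eta')$ by (P3). Otherwise $f(\{y\})\le C\log N$ by \eqref{eq:slice} with $\eta'$ in place of $\eta$. Hence $f\le o(N)$. Now \eqref{eq:slice} gives $f(\{y\})\le-cN$ for all $|y|>\eta$, and (P2) finishes the proof.
\end{proof}

\section{Asymptotic normality of the planted free energy in the critical window}\label{sec:window}

In this section and the next we are in regime (H) or (C), and $\zeta=\beta_N^2\xi$. Since $2\alpha_2\beta^2<1$, we can fix $\eta$ so small that $|\zeta(y)|\le(\frac12-c)y^2$ for $|y|\le\eta$. In regime (C) we also require $\eta<q_1/2$. Recall that
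\begin{equation}\label{eq:HS}
E^{\otimes2}[e^{aNR^2}]\le(1-2a)^{-1/2}\qquad\text{for }0\le a<1/2.
\end{equation}
In particular $\E[L-L^\out]\le C$.

\begin{proposition}[Dichotomy for the planted partition function]\label{prop:dich}
Let $L$ and $L'$ be built from the same $W$ and from independent planted configurations $\sigma^*$ and $\tau^*$. Then
\begin{equation}\label{eq:one}
\P(L\le N^2)\to\vartheta,\qquad\P(L\le\sqrt N,\ L^\out\le N^{-3})\to\vartheta.
\end{equation}
Moreover, for bounded continuous $g$ and $z\sim\mathcal N(0,1)$,
\begin{equation}\label{eq:two}
\E\big[g(\sqrt NR(\sigma^*,\tau^*))1_{\{L\le N^2,\,L'\le N^2\}}\big]\to\vartheta^2\E[g(z)].
\end{equation}
\end{proposition}

In regime (H) this follows from Corollary \ref{cor:out} and $\E[L-L^\out]\le C$. For the rest of the section we assume (C), and set
\[
K=\log N,\qquad t_*=1-K/\sqrt N,\qquad\varepsilon=K^{-2},\qquad A_j=[q_j-\varepsilon,q_j+\varepsilon].
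\]
The difference $\phi-\phi_{\beta_c}$ and its derivative are $O(N^{-1/2})$ on $[0,1]$. By Lemma \ref{lem:phi} there is therefore a fixed $d$ such that
\begin{equation}\label{eq:phiN}
\begin{gathered}
\sqrt N\phi(q_j)\to u\beta_c\xi(q_j),\qquad\phi(y)-\phi(q_j)\le C|y-q_j|/\sqrt N\quad\text{on }[0,1],\\
\phi\le-c\varepsilon^d\quad\text{on }[\eta,1]\setminus\textstyle\bigcup_iA_i.
\end{gathered}
\end{equation}

We first show that at time $t_*$ the interpolation with parameter $q_j$ already selects the overlap $q_j$.

\begin{lemma}[Sharp estimate up to time $t_*$]\label{lem:sharp}
Let $q=q_j$ and $A=A_j$. Then $\E\la1_{m\notin A}\ra_{q,t_*}\to0$ and $f_{q,t_*}-f_{q,t_*}(A)\le C$. Furthermore $f_{q,t_*}=N\phi(q)+o(\sqrt N)$, and
\begin{equation}\label{eq:L2}
\int_0^{t_*}\E\big\la(m-q)^2+(R_{12}-q)^2\big\ra_{q,t}\,dt=o(N^{-1/2}).
\end{equation}
\end{lemma}

\begin{proof}
We apply Section \ref{sec:planted} to $\chi=\zeta_{q,t_*}$. Note that
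\[
f_\chi(\cdot)=f_{q,t_*}(\cdot)+\tfrac12K\sqrt N\theta(q),\qquad N\phi_\chi(q)=N\phi(q)+\tfrac12K\sqrt N\theta(q).
\]
By Proposition \ref{prop:bounds}(a), $f_\chi\ge N\phi_\chi(q)-1\ge cK\sqrt N$. Strict convexity of $\psi$ gives, for $y\in[\eta,1]$,
\[
\phi_\chi(y)-\phi_\chi(q)\le t_*(\phi(y)-\phi(q))-cK(y-q)^2/\sqrt N.
\]
By \eqref{eq:phiN} the right-hand side is at most $C\varepsilon/\sqrt N$ on $A$, and at most $-cK/\sqrt N$ on $[\eta,1]\setminus A$.

We claim that $f_\chi(\{y\})\le f_\chi-cK\sqrt N$ for every $y\notin A$. For $y\ge\eta$ this follows from \eqref{eq:slice}. For $|y|\le\eta$, (P3) gives $f_\chi(\{y\})\le-cNy^2+CK\sqrt N|y|\le CK^2$. For $y\le-\eta$ it follows from (P3), because $\chi(-y)-\chi(y)\ge cK/\sqrt N$.

Since $K\gg\sqrt{\log N}$, (P2) now gives $f_\chi(A^c)\le f_\chi-cK\sqrt N$, and then $f_\chi(A)\ge f_\chi-C\sqrt N$. By concentration, $\E\la1_{m\notin A}\ra_{q,t_*}\to0$ and
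\[
f_\chi-f_\chi(A)\le\log2+\E\big(\log L_\chi(A^c)-\log L_\chi(A)\big)_+\le C.
\]
Since $\varepsilon\log N\to0$, Proposition \ref{prop:bounds}(b) gives $f_\chi(A)\le N\phi_\chi(q)+o(\sqrt N)$. Thus $f_{q,t_*}-f_{q,0}=o(\sqrt N)$. Now \eqref{eq:L2} follows from \eqref{eq:deriv}, \eqref{eq:D}, Lemma \ref{lem:neg} and the Nishimori identity.
\end{proof}

Next we compare times $t_*$ and $1$ for a fixed realization of the disorder. Write $W=W_*+W'$, where the summands are independent with covariances $t_*N\zeta(R)$ and $(1-t_*)N\zeta(R)$. Let $X_j$ be $N^{-1/2}\Lambda_{q_j,t_*}$, built with $W_*$ in place of $\sqrt{t_*}W$.

\begin{lemma}[From time $t_*$ to time $1$]\label{lem:last}
It holds that
\[
N^{-1/2}\log L\ge\max_jX_j-o_P(1),\qquad N^{-1/2}\log L^\out\le\max_jX_j+o_P(1).
\]
\end{lemma}

\begin{proof}
Fix $q=q_j$ and $A=A_j$. For $t\in[t_*,1]$, realize $\cH_{q,t}$ with $W_*+\sqrt{(t-t_*)/(1-t_*)}\,W'$ in place of $\sqrt tW$. Let $\cF$ be the $\sigma$-algebra generated by $W_*$ and $\sigma^*$. Given $\cF$, the variables $\Lambda_{q,t}$ and $\Lambda_{q,t}(A)$ have variance at most $CK\sqrt N=o(N)$. So it suffices to compare conditional means. The first formula in \eqref{eq:deriv} also holds conditionally on $\cF$.

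\emph{Upper bound.} By Lemma \ref{lem:sharp} and \eqref{eq:deriv}, $f_{q,t}(A)\ge f_{q,t}-CK\sqrt N$ for $t\in[t_*,1]$, so Lemma \ref{lem:neg} applies. Together with \eqref{eq:D} it gives
\[
\E[\Lambda_{q,1}(A)-\Lambda_{q,t_*}(A)\mid\cF]\le CK\sqrt N\varepsilon^2+o_P(1).
\]
As $K\varepsilon^2\to0$, we get $N^{-1/2}\log L(A_j)\le X_j+o_P(1)$.

It remains to bound the other overlaps. By Lemma \ref{lem:sharp} and \eqref{eq:deriv} we have $f=O(K\sqrt N)$. If $\xi$ is even then $L(-A_j)=L(A_j)$. If not, then $f(-A_j)\le-cN$ by (P2) and (P3). By \eqref{eq:slice}, \eqref{eq:phiN} and (P2), all remaining overlaps $|y|>\eta$ contribute at most $e^{-N^{3/4}}$ with probability tending to one. The $X_j$ are tight by Lemma \ref{lem:sharp} and (P2), so the upper bound follows.

\emph{Lower bound.} Let $\Delta=\E[\Lambda_{q,1}-\Lambda_{q,t_*}\mid\cF]$. The Nishimori identity fails conditionally on $\cF$, so we argue as follows. Let $\cY=W_*+t_*N\zeta(R(\cdot,\sigma^*))$. Then $\Delta$ is a function of $(\cY,\sigma^*)$, so $\{\Delta<0\}=\{\sigma^*\in S\}$ for a $\cY$-measurable set $S\subset\{\pm1\}^N$. By Bayes' formula, the Gibbs measure $G_t$ of $\cH_{q,t}$ is the law of $\sigma^*$ given $(\cY,\cH_{q,t})$. Define
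\[
g(t)=\E\big[1_{\sigma^*\in S}\log E[e^{\cH_{q,t}(\sigma)}1_{\sigma\in S}]\big].
\]
Then
\[
g(t)-\E[1_{\sigma^*\in S}\Lambda_{q,t}]=\E[G_t(S)\log G_t(S)]\in[-1,0].
\]
Write $\la\cdot\ra_S$ for averages under $G_t(\cdot\mid S)$. We apply \eqref{eq:ibp} given $\cF$, and then average over $\sigma^*$ given $(\cY,\cH_{q,t})$. This yields
\[
g'(t)=N\E\big[1_{\sigma^*\in S}\la D_q(m)-\tfrac12D_q(R_{12})\ra_S\big]=\tfrac N2\E\big[G_t(S)\la D_q(R_{12})\ra_S\big].
\]
We have $G_t(S)\la\nn(R_{12})\ra_S\le G_t(S)\la\nn(R_{12})\ra_S^{1/2}\le\la\nn(R_{12})\ra_{q,t}^{1/2}$. So \eqref{eq:D} and Lemma \ref{lem:neg} give $g'\ge-1$. Therefore $\E[\Delta1_{\Delta<0}]\ge-2$, which proves the lower bound.
\end{proof}

To find the joint law of the $X_j$ for two planted configurations, we run $2k$ interpolations together. They are indexed by $a=(j,i)$ with $1\le j\le k$ and $i\in\{1,2\}$. System $a$ has Hamiltonian $\cH_{q_j,t}$, built from a common $W$, a planted configuration $\sigma^{*,i}$ and a Brownian motion $\mathbf B^i$. These five objects are independent. Write $q_a=q_j$. Let $q_{ab}=q_a\wedge q_b$ if $a$ and $b$ share their planted configuration, and $q_{ab}=0$ otherwise. Put $r_a=\zeta'(q_a)$ and $r_{ab}=\zeta'(q_{ab})$.

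\begin{lemma}[Overlap between two systems]\label{lem:cross}
For all $a,b$ we have
\[
\int_0^{t_*}\E\la(R_{12}-q_{ab})^2\ra_{a,b}\,dt\to0.
\]
\end{lemma}

\begin{proof}
The case $a=b$ is contained in \eqref{eq:L2}, so let $a\ne b$. By \eqref{eq:L2}, passage to subsequences and bounded convergence, we may fix $t\in(0,1)$ and assume that in each system both $m$ and $R_{12}$ converge in probability to its value $q_a$. We must show that $R_{12}\to q_{ab}$ under $\E\la\cdot\ra_{a,b}$.

\emph{Removing a spin.} Write $\sigma=(\rho,\epsilon)$ with $\epsilon=\sigma_N$, and $W(\sigma)=W^+(\rho)+\epsilon W^-(\rho)$. The processes $W^\pm$ are independent, and $W^-$ has covariance $\zeta'(\rho\cdot\rho'/N)+O(1/N)$. The Hamiltonian of system $a=(j,i)$ is $U_a(\rho)+\epsilon h_a(\rho)$, where
\[
h_a(\rho)=\sqrt t\,W^-(\rho)+\sqrt{1-t}\,\mathbf B^i_N(r_a)+\sigma^{*,i}_N\big(t\zeta'(m)+(1-t)r_a+O(1/N)\big).
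\]
The functions $U_a$ are measurable with respect to the $\sigma$-algebra $\mathcal U$ generated by $W^+$ and the first $N-1$ coordinates of the $\mathbf B^i$ and $\sigma^{*,i}$.

Let $\nu_a$ be the Gibbs measure of $U_a$. The $\rho$-marginal of system $a$ has density $\cosh h_a/\nu_a(\cosh h_a)$ with respect to $\nu_a$. Since $\cosh\ge1$ and $\E\nu_a(\cosh^2h_a)\le C$, convergence in probability of overlaps transfers in both directions between the systems and the measures $\nu_a$.

Let $v_a=\nu_a(\rho)/\sqrt N$, $Q_a=\nu_a(\rho\rho^\top)/N$ and $\varrho=v_a\cdot v_b$. Then $|v_a|^2\to q_a$, so $|\varrho|\le\sqrt{q_aq_b}+o_P(1)$. Since $Q_a-v_av_a^\top$ is positive semi-definite, its squared Hilbert-Schmidt norm is at most $\operatorname{tr}Q_a^2-|v_a|^4$. This is the variance of the overlap under $\nu_a^{\otimes2}$, which is $o_P(1)$. The overlap under $\nu_a\otimes\nu_b$ therefore has mean $\varrho$ and variance $\operatorname{tr}(Q_aQ_b)-\varrho^2=o_P(1)$. So it suffices to prove that $\varrho\to q_{ab}$.

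\emph{The cavity equation.} Condition on $\mathcal U$ and on the signs $\sigma_N^{*,i}$, and let $\bar h_a=\nu_a(h_a)$. At two independent samples from $\nu_a$, the Gaussian process $h_a-\bar h_a$ has means $o_P(1)$, covariance $o_P(1)$ and variances $w_a+o_P(1)$, where $w_a=t(\zeta'(1)-r_a)$. Computing two moments gives $\nu_a(e^{\pm(h_a-\bar h_a)})=e^{w_a/2}+o_P(1)$. Hence
\[
\la\sigma_N\ra_a=\nu_a(\sinh h_a)/\nu_a(\cosh h_a)=\tanh\bar h_a+o_P(1).
\]
Up to errors $o_P(1)$, the Gaussian pair $(\bar h_a,\bar h_b)$ has means $r_a,r_b$ multiplied by the respective signs, variances $r_a,r_b$, and covariance $t\zeta'(\varrho)+(1-t)r_{ab}$.

For the rest of the proof we replace $\zeta$ by its limit $\beta_c^2\xi$. Let $c_{a,n}$ be the coefficients of $z\mapsto\tanh(r_a+\sqrt{r_a}z)$ in the orthonormal Hermite basis. By \eqref{eq:mart} and Lemma \ref{lem:phi}, $\sum_nc_{a,n}^2=q_a$. Averaging also over the signs, we obtain $\E[\la\sigma_N\ra_a\la\sigma_N\ra_b\mid\mathcal U]=\Psi(\varrho)+o_P(1)$, where
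\[
\Psi(x)=\sum_{n\ge0}\omega_nc_{a,n}c_{b,n}\Big(\frac{t\zeta'(x)+(1-t)r_{ab}}{\sqrt{r_ar_b}}\Big)^n.
\]
Here $\omega_n=1$ if $a$ and $b$ share their planted configuration, and $\omega_n=1_{n\text{ odd}}$ otherwise.

\emph{The fixed point.} For complex $|x|\le\sqrt{q_aq_b}$ we have $|\zeta'(x)|\le\sqrt{r_ar_b}$ by Cauchy-Schwarz. Also $r_{ab}<\sqrt{r_ar_b}$ and $t<1$. So $\Psi$ is holomorphic near this closed disc, and $|\Psi|<\sqrt{q_aq_b}$ on it. By Rouch\'e's theorem $\Psi$ has exactly one fixed point in the disc. That point is $q_{ab}$: for different planted configurations $\Psi(0)=0$, and otherwise $\Psi(q_{ab})=\gamma(r_{ab})=q_{ab}$ by \eqref{eq:mart}.

Finally, $\la R_{12}\ra_{a,b}=N^{-1}\sum_n\la\sigma_n\ra_a\la\sigma_n\ra_b=\varrho+o_P(1)$. By symmetry between sites, for continuous $g$,
\[
\E[\varrho g(\varrho)]=\E[\la\sigma_N\ra_a\la\sigma_N\ra_b\,g(\varrho)]+o(1)=\E[\Psi(\varrho)g(\varrho)]+o(1).
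\]
Taking $g(x)=x-\Psi(x)$ near $[-\sqrt{q_aq_b},\sqrt{q_aq_b}]$ shows that $\varrho-\Psi(\varrho)=o_P(1)$. Hence $\varrho\to q_{ab}$.
\end{proof}

\begin{lemma}[Joint central limit theorem]\label{lem:clt}
Let $X_a(t)$ be $N^{-1/2}$ times the log partition function of system $a$. The vectors $(X_{(j,1)}(t_*))_j$ and $(X_{(j,2)}(t_*))_j$ and the variable $\sqrt NR(\sigma^{*,1},\sigma^{*,2})$ converge jointly in law. The limit consists of two copies of $(\cG_j+u\beta_c\xi(q_j))_j$ and a standard Gaussian, all independent. Moreover $\Sigma_{jj}>0$ and $0<\vartheta(u)<1$.
\end{lemma}

\begin{proof}
Let $\Phi_t=\exp\big(\mathrm i\sum_a\lambda_aX_a(t)+\mathrm i\lambda_0\sqrt NR(\sigma^{*,1},\sigma^{*,2})\big)$. By \eqref{eq:ibp},
\[
\begin{split}
\frac d{dt}\E\Phi_t={}&\mathrm i\sqrt N\sum_a\lambda_a\E\big[\Phi_t\la D_{q_a}(m)-\tfrac12D_{q_a}(R_{12})\ra_a\big]\\
&-\frac12\sum_{a,b}\lambda_a\lambda_b\E\big[\Phi_t\la\zeta(R_{12})-r_{ab}R_{12}\ra_{a,b}\big].
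\end{split}
\]
By \eqref{eq:L2} the first line tends to zero in $L^1([0,t_*])$. By Lemma \ref{lem:cross}, the Gibbs average in the second line may be replaced by $-\theta(q_{ab})$, with an error that also tends to zero in $L^1([0,t_*])$. Hence
\[
\E\Phi_{t_*}=\exp\Big(\frac12\sum_{a,b}\lambda_a\lambda_b\theta(q_{ab})\Big)\E\Phi_0+o(1).
\]
The vectors $(X_{(j,i)}(0))_j$, $i=1,2$, are independent of each other and of the planted configurations. Each is a normalized sum of $N$ i.i.d.\ vectors, with mean $(\sqrt N\phi(q_j))_j$ and the covariance of $(\ell(\zeta'(q_j)))_j$. The classical central limit theorem and \eqref{eq:phiN} give the claimed convergence. In particular $\Sigma$ is positive semi-definite.

By (P2) the covariance matrix of $(X_{(j,1)}(t_*))_j$ converges to $\Sigma$. Integration by parts and Lemma \ref{lem:sharp} give
\[
\Cov\big(X_{(j,1)}(t_*),N^{-1/2}W(\sigma^{*,1})\big)=\sqrt{t_*}\,\E\la\zeta(m)\ra_{q_j,t_*}\to\beta_c^2\xi(q_j).
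\]
By Cauchy-Schwarz, $(\sum_j\lambda_j\xi(q_j))^2\le C\lambda^\top\Sigma\lambda$ for all $\lambda\in\mathbb R^k$. So $\Sigma_{jj}>0$, which gives $\vartheta(u)<1$. Also the positive vector $(\xi(q_j))_j$ lies in the range of $\Sigma$, which is the support of $\cG$. This gives $\vartheta(u)>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dich} in regime (C)]
By Lemma \ref{lem:clt}, $\max_jX_j$ has a limit law with no atom at zero. By Lemma \ref{lem:last} and $\E[L-L^\out]\le C$, both events in \eqref{eq:one} therefore differ from $\{\max_jX_j<0\}$ by events of vanishing probability. The same holds for $L'$. Now \eqref{eq:one} and \eqref{eq:two} follow from Lemma \ref{lem:clt}.
\end{proof}

\section{Partition function determined by the $2$-spin component; Proof of Theorem \ref{thm:est}}\label{sec:second}

Let $e(\sigma)=\exp(\beta_NH_N(\sigma)-N\zeta(1)/2)$, so that $\hat Z_N=E[e(\sigma)]$. Let $\hat Z^\out(\sigma)$ be the part of $\hat Z_N$ coming from configurations $\tau$ with $|R(\sigma,\tau)|>\eta$.

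\begin{proof}[Proof of Theorem \ref{thm:est}]
Define
\[
\tilde Z=E\big[e(\sigma)1_{\{\hat Z_N\le N,\ \hat Z^\out(\sigma)\le N^{-2}\}}\big].
\]
By (P1) and \eqref{eq:one},
\[
\E\big|\hat Z_N1_{\hat Z_N\le N}-\tilde Z\big|=\P(L\le N,\ L^\out>N^{-2})\to0.
\]
Since $\P(\hat Z_N>N)\le1/N$, it follows that $\hat Z_N-\tilde Z\overset P\to0$. We will show that
\begin{equation}\label{eq:L2goal}
\E[(\tilde Z-\vartheta\Zt)^2]\to0.
\end{equation}

Let $\sigma^*,\tau^*$ be independent and uniform, with overlap $R$, and set
\[
w=e^{N\zeta(R)}1_{|R|\le\eta},\qquad w'=e^{N\beta\beta_N\alpha_2R^2}.
\]
By \eqref{eq:HS} both weights are uniformly integrable. By the central limit theorem for $\sqrt NR$, their means tend to $(1-2\alpha_2\beta^2)^{-1/2}=e^{s^2}$. In the same way $\E[(\Zt)^2]\to e^{s^2}$.

\emph{Second moment.} Pairs with overlap larger than $\eta$ in absolute value contribute at most $N^{-2}$ to $\E[\tilde Z^2]$. For the other pairs we change measure as in (P1), and get
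\[
\E[\tilde Z^2]\le N^{-2}+\E[w1_{L''\le N}].
\]
Here $L''$ is the partition function with both $\sigma^*$ and $\tau^*$ planted. In terms of the Gibbs measure belonging to $L$, Jensen's inequality gives
\[
L''=L\,\la e^{N\zeta(R(\sigma,\tau^*))}\ra\ge L\exp\big(-\la N|\zeta(R(\sigma,\tau^*))|\ra\big).
\]
The exponent has bounded mean, because $\tau^*$ is independent of this Gibbs measure. The same holds with the roles of $\sigma^*$ and $\tau^*$ exchanged. So $L''\ge\max(L,L')/N$ with probability tending to one. Uniform integrability and \eqref{eq:two} give
\[
\limsup_N\E[\tilde Z^2]\le\vartheta^2e^{s^2}.
\]

\emph{Mixed moment.} Similarly, $\E[\tilde Z\Zt]=\E[w'1_{\mathcal E}]$. Here $\mathcal E$ is the event that $L\le N$ and $L^\out\le N^{-2}$ after $N\beta\beta_N\alpha_2R(\cdot,\tau^*)^2$ has been added to $\cH$. This addition multiplies $L$ and $L^\out$ by factors whose conditional mean given $(W,\sigma^*)$ is $\E[w']\le C$. So, up to an event of vanishing probability, $\mathcal E$ contains $\{L\le\sqrt N,\ L^\out\le N^{-3}\}$. The latter event is independent of $R$. By \eqref{eq:one},
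\[
\liminf_N\E[\tilde Z\Zt]\ge\vartheta e^{s^2}.
\]

Expanding the square now proves \eqref{eq:L2goal}. By \eqref{eq:BB} the sequence $\log\Zt$ is tight, so $\hat Z_N/\Zt\overset P\to\vartheta$. Since $\vartheta>0$, the second claim follows from \eqref{eq:BB}.
\end{proof}

\section{Rescaled fluctuations; Proof of Theorem \ref{thm:resc}}

Here $\zeta=\beta^2\xi$, and in both parts Corollary \ref{cor:out} applies. For $\iota>0$ we now use the truncation $\tilde Z=E[e(\sigma)1_{\hat Z^\out(\sigma)\le\iota}]$. It satisfies
\begin{equation}\label{eq:trunc}
\E|\hat Z_N-\tilde Z|=\P(L^\out>\iota),\qquad\tilde Z^2\le E^{\otimes2}[e(\sigma)e(\tau)1_{|R|\le\eta}]+\iota\hat Z_N.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:resc}(a)]
Let $p\ge3$ be the lowest degree in $\xi$. Then $cN^{2-p}\le v_N\to0$. Take $\eta$ as in Section \ref{sec:window} and $\iota=e^{-cN}$ as in Corollary \ref{cor:out}. By \eqref{eq:trunc}, Taylor expansion and \eqref{eq:HS},
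\[
\E[\tilde Z^2]\le1+v_N+O(N^{3-3p/2})=1+v_N+o(v_N).
\]
Let
\[
P_N=1+E[\beta H_N]+\tfrac12E[\beta^2H_N^2-N\zeta(1)],
\]
where in this formula $H_N^2$ is the square of $H_N$. This is the projection of $\hat Z_N$ on the Wiener chaoses of order at most two, so $\E[\hat Z_NP_N]=\E[P_N^2]=1+v_N$. In the planted model $P_N$ has second moment $O(N^4)$. So (P1) and Cauchy-Schwarz show that $\E[(\hat Z_N-\tilde Z)P_N]$ is exponentially small. Hence $\E[(\tilde Z-P_N)^2]=o(v_N)$, and $\hat Z_N=P_N+o_P(\sqrt{v_N})$.

In the Walsh basis, $\beta H_N(\sigma)=\sum_S\sqrt{\lambda_S}\,g_S\prod_{i\in S}\sigma_i$, where the $g_S$ are independent standard Gaussians and $\lambda_S$ depends only on $|S|$. Then
\[
P_N-1=\sqrt{\lambda_\emptyset}\,g_\emptyset+\frac12\sum_S\lambda_S(g_S^2-1),\qquad v_N=\lambda_\emptyset+\frac12\sum_S\lambda_S^2.
\]
We have $\lambda_\emptyset^2\le v_N^2$, and $\lambda_S^2\le2v_N/N$ for $0<|S|<N$. For $|S|=N$, the value $\lambda_S\le N\beta^2\sum_{n\ge N}\alpha_n$ is exponentially small. Thus $\max_S\lambda_S^2=o(v_N)$, and Lyapunov's theorem gives $(P_N-1)/\sqrt{v_N}\overset D\to\mathcal N(0,1)$. Since $v_N\to0$, the same holds for $\log\hat Z_N/\sqrt{v_N}$.
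\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:resc}(b)]
Now $\zeta(x)=x^2/2+O(x^4)$. We first estimate a fractional moment in the planted model for $\zeta_2(x)=x^2/2$. There $D_y\ge0$ and $\theta(y)=y^2/2$. For a possible overlap $y>0$ and $\Lambda=\Lambda_{y,t}(\{y\})$, formula \eqref{eq:ibp} gives
\[
\frac d{dt}\E e^{\Lambda/2}=-\frac N8\E\big[e^{\Lambda/2}\la D_y(R_{12})+\theta(y)\ra\big]\le-\frac{Ny^2}{16}\E e^{\Lambda/2}.
\]
At $t=0$,
\[
\E e^{\Lambda/2}\le\E e^{\Lambda_{y,0}/2}=e^{-Ny^2/8}\big(e^{-3y/4}\,\E\cosh^{3/2}B(y)\big)^N.
\]
Taylor expansion gives $\log\E\cosh^{3/2}B(y)=\frac34y+\frac3{16}y^2-\frac1{16}y^3+O(y^4)$. So $\E L_{\zeta_2}(\{y\})^{1/2}\le e^{-Ny^3/16+CNy^4}$, and by symmetry the same bound holds at $-y$. Integrating out the higher order interactions by Jensen's inequality, we get
\[
\E L(\{y\})^{1/2}\le e^{-N|y|^3/16+CNy^4}.
\]
We use this for $N^{-3/10}<|y|\le\eta_0$, with $\eta_0$ a small constant, and Corollary \ref{cor:out} for $|y|>\eta_0$. With the choices $\eta=N^{-3/10}$ and $\iota=N^{-3}$ we obtain $\P(L^\out>\iota)\le N^{-3}$.

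Now condition on $J$. We have $\E[\hat Z_N\mid J]=\Zt$, and by \eqref{eq:trunc}
\[
\E[\tilde Z^2\mid J]\le e^{CN\eta^4}(\Zt)^2+N^{-3}\Zt,
\]
where $N\eta^4\to0$. With probability tending to one, $\E[\hat Z_N-\tilde Z\mid J]\le N^{-2}$ by \eqref{eq:trunc}, and $\Zt\ge1/N$ by \eqref{eq:DH}. The conditional Chebyshev inequality gives $\hat Z_N/\Zt\overset P\to1$, and \eqref{eq:DH} finishes the proof.
\end{proof}

\section{Derivation of Theorem \ref{thm:main} and Corollary \ref{cor:pure} from Theorem \ref{thm:est}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The limit \eqref{eq:main} follows from Theorem \ref{thm:est} and \eqref{eq:BB}.

Let $\beta>\beta_c$. Then $\phi_\beta(q)>0$ for some $q>0$. By Proposition \ref{prop:bounds}(a) and (P2), $\P(L\le e^{cN})\le e^{-cN}$ for some $c>0$. By (P1) and Markov's inequality,
\[
\P(\hat Z_N>e^{-cN/2})\le e^{cN/2}\,\P(L\le e^{cN})+e^{-cN}\to0.
\]

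Finally let $\beta=\beta_c=1/\sqrt{2\alpha_2}$, and take $\beta'<\beta$. In law, $\beta H_N$ is the sum of $\beta'\sqrt{\alpha_2}H_N^2$ and an independent centered Gaussian process. Conditional Jensen, \eqref{eq:BB} at $\beta'$ and uniform integrability give
\[
\limsup_N\E[\hat Z_N^{1/2}]\le(1-2\alpha_2\beta'^2)^{1/16}.
\]
Letting $\beta'\uparrow\beta$ shows that $\hat Z_N\overset P\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pure}]
Since $\alpha_2=0$, the transition is discontinuous and $\Zt=1$. By Theorem \ref{thm:est} it remains to show that $k=1$.

Let $\kappa=1/(p-1)\in(0,1)$. Two points of $T$ would give three critical points of $\phi_{\beta_c}$ in $(0,1)$. At each of them $r=\beta_c^2\xi'(q)$ gives the same value of $\gamma(r)r^{-\kappa}$. By Rolle's theorem, $\gamma'(r)-\kappa\gamma(r)/r$ would then have two positive zeros.

Let $Y=(1+w^2)/2$, where $w$ has density $\sech(\pi w/2)$ on $(0,\infty)$, and let $g$ be the density of $Y$. By \eqref{eq:laplace},
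\[
\gamma'(r)-\kappa\frac{\gamma(r)}r=\int_0^\infty e^{-ry}\big[yg(y)-\kappa\P(Y>y)\big]\,dy.
\]
The bracket is negative for $y<1/2$. For $y=(1+w^2)/2>1/2$ it is positive, because
\[
yg(y)=\frac{1+w^2}{2w}\sech(\pi w/2)\ge\sech(\pi w/2)\ge\P(Y>y).
\]
The last inequality holds since the density of $w$ is log-concave, so that its hazard rate is at least its value $1$ at zero. Thus $e^{r/2}(\gamma'(r)-\kappa\gamma(r)/r)$ is strictly decreasing and has at most one zero. This contradiction shows that $k=1$.
\end{proof}

\end{document}
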